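\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Self-maps of Teichm\"uller space]{Self-maps of Teichm\"uller space and holomorphic contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The identity is isolated among the holomorphic self-maps of any Teichm\"uller space of finite dimension at least two. Consequently no such space is holomorphically contractible, and none is biholomorphic to a star-shaped domain.
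\end{abstract}
\maketitle

\section{Introduction}

The Teichm\"uller space $\T=\T_{g,n}$ parametrizes marked Riemann surfaces of genus $g$ with $n$ punctures. It is a complex manifold of dimension $m=3g-3+n$, which we assume to be positive. It is homeomorphic to a ball and biholomorphic to a bounded domain in $\C^m$. We write $\Hol(\T)$ for the space of holomorphic maps $\T\to\T$, with the topology of locally uniform convergence. The space $\T$ is \emph{holomorphically contractible} if some path in $\Hol(\T)$ joins the identity to a constant map. A \emph{one-parameter semigroup} is a path $(f_s)_{s\geq0}$ in $\Hol(\T)$ with $f_0=\id$ and $f_{s+s'}=f_s\circ f_{s'}$. A domain in $\C^m$ is \emph{star-shaped} if it contains the segments joining one of its points to all the others. We prove two theorems.

\begin{theorem}\label{t:isolated}
If $m\geq2$, then the identity is an isolated point of $\Hol(\T)$.
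\end{theorem}

\begin{theorem}\label{t:tfae}
Each of these conditions on $\T$ implies all the others:
\begin{enumerate}[(i)]
\item\label{i:one} $m=1$.
\item\label{i:convex} $\T$ is biholomorphic to a convex domain in $\C^m$.
\item\label{i:star} $\T$ is biholomorphic to a star-shaped domain in $\C^m$, bounded or not.
\item\label{i:contr} $\T$ is holomorphically contractible.
\item\label{i:semi} $\Hol(\T)$ contains a nonconstant one-parameter semigroup.
\item\label{i:noniso} The identity is not isolated in $\Hol(\T)$.
\end{enumerate}
\end{theorem}

By the work of Royden \cite{Royden} and Earle and Kra \cite{EK}, the identity is isolated among the \emph{automorphisms} of $\T$ when $m\geq 2$. Theorem \ref{t:isolated} removes the hypothesis of invertibility. The difference is substantial: many bounded convex domains have no automorphism but the identity, yet all of them are mapped into themselves by homotheties close to the identity.

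Siu conjectured that the Teichm\"uller space of a closed surface of genus at least two is not biholomorphic to a bounded convex domain. Markovic \cite{Markovic} proved this by showing that its Carath\'eodory and Kobayashi metrics differ, whereas they agree on convex domains by Lempert's theorem \cite{Lempert}. Gekhtman and Markovic \cite{GM} treated $\T_{0,5}$ and $\T_{1,2}$. Gupta and Seshadri \cite{GS} ruled out bounded domains that are locally strictly convex at some boundary point. Failure of star-shapedness has been proved for one particular realization of Teichm\"uller space, the Bers embedding; see Krushkal \cite{Krushkal1}. Theorem \ref{t:tfae} applies to every realization. Lempert's theorem does not extend to star-shaped domains, and our argument makes no use of it or of the Carath\'eodory metric. In particular, it gives a new proof of Siu's conjecture.

The problem of whether Teichm\"uller spaces are holomorphically contractible dates from the 1970s, when it arose in the study of algebraic equations over Banach algebras; see \cite{Krushkal2} for its history. Zaidenberg and Lin \cite{ZL} showed that a contractible bounded domain of holomorphy need not be holomorphically contractible. Theorem \ref{t:tfae} answers the question for all $g$ and $n$. We point out that a positive answer for punctured spheres is asserted in \cite{Krushkal2}. That assertion is incompatible with Theorem \ref{t:tfae}.

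Two ideas in the proof come from the theory of convex domains. The first is to rescale by a divergent sequence of automorphisms in order to produce a one-parameter group of automorphisms, as Frankel \cite{Frankel} did for convex domains with a compact quotient. The second is to study the generator of a semigroup through the Kobayashi metric (Abate \cite{Abate}) and through its projections to complex geodesics (Bracci, Contreras and D\'iaz-Madrigal \cite{BCD}), where the one-variable theory of Berkson and Porta \cite{BP} applies. We have neither convexity nor a compact quotient, and we know nothing about the boundary. We use instead the recurrence and hyperbolicity of the Teichm\"uller flow, together with the fact that its unstable leaves are totally real in period coordinates.

\section{Background}

\subsection{Quadratic differentials, the principal stratum, period coordinates}

A general reference for Teichm\"uller theory is \cite{Hubbard}. Let $\pi:\Q\to\T$ be the bundle whose fiber $\Q(X)$ is the space of integrable holomorphic quadratic differentials on $X$. It is the holomorphic cotangent bundle of $\T$: if a tangent vector $v$ is represented by a Beltrami differential $\nu$, then $\langle q,v\rangle=\int_Xq\nu$. A superscript $1$, as in $\Q^1$, restricts to differentials of area $\int|q|=1$. Let $\Gamma$ be the group of automorphisms of $\T$ induced by mapping classes. It acts properly discontinuously on $\T$ and on $\Q$.

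The group $GL_2^+(\mathbb{R})$ acts continuously on the nonzero elements of $\Q$, by postcomposition with the charts in which $q=dz^2$. This action commutes with $\Gamma$. The \emph{Teichm\"uller flow} is the action of
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.$$
By Teichm\"uller's theorem, $(t,q)\mapsto\pi(g_tq)$ is a homeomorphism from $(0,\infty)\times\Q^1(X)$ to $\T\setminus\{X\}$, and the Teichm\"uller distance satisfies $d(X,\pi(g_tq))=t$. Closed balls for $d$ are compact.

Suppose that $m\geq2$. The \emph{principal stratum} $\PP\subset\Q$ consists of the differentials with only simple zeros and with a simple pole at every puncture. It is the complement of a proper analytic subset, so it is open, dense and connected. Let $E\simeq\mathbb{R}^{2m}$ be the anti-invariant part of the real cohomology of the double cover on which $\sqrt q$ is defined. The class of $\sqrt q$ gives local holomorphic coordinates on $\PP$, the \emph{period coordinates}
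$$z=x+iy\in E\otimes\C.$$
The area of $q$ is $\Omega(x,y)$, where $\Omega$ is a real symplectic form on $E$. We extend $\Omega$ complex bilinearly. Multiplying $q$ by $\lambda^2$ multiplies $z$ by $\lambda$, and $g_t$ sends $x+iy$ to $e^tx+ie^{-t}y$. In particular, each $g_t$ is real-analytic on $\PP$.

\subsection{The Teichm\"uller flow}

The Masur--Veech measure $\mu$ on $\PP^1$ has a smooth positive density. It is invariant under $\Gamma$, under $g_t$, and under the rotations $q\mapsto e^{i\theta}q$.

\begin{theorem}[\cite{Masur,Veech}]\label{t:finite}
The measure induced by $\mu$ on $\PP^1/\Gamma$ is finite.
\end{theorem}

We measure tangent vectors to $\PP$ with the continuous, $\Gamma$-invariant norm of Avila, Gou\"ezel and Yoccoz \cite{AGY}. It is given by $|v|=\sup_\sigma|v(\sigma)|/|z(\sigma)|$, where $\sigma$ runs over the saddle connections of the double cover. We denote the resulting path metric by $\dist$. If $v\in E$ is real, then
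\begin{equation}\label{e:monotone}
|Dg_{-t}\,v|=\sup_\sigma\frac{|v(\sigma)|}{|x(\sigma)+ie^{2t}y(\sigma)|}
\quad\text{is nonincreasing in }t.
\end{equation}

\begin{theorem}[\cite{Veech}; see also \cite{Forni}]\label{t:hyp}
For $\mu$-almost every $q\in\PP^1$, with periods $x+iy$, every $v\in E$ with $\Omega(v,y)=0$ satisfies $|Dg_{-t}\,v|\to0$ as $t\to+\infty$.
\end{theorem}

This expresses the positivity of the Lyapunov exponents along the strong unstable foliation. By recurrence and \eqref{e:monotone}, the statement for any other continuous invariant norm implies the statement for ours.

A \emph{box} $B$ is the intersection of $\PP^1$ with a closed ball in a period chart, centered at a point of $\PP^1$. Its \emph{plaques} are the sets $B_y$ on which the coordinate $y$ is constant. A plaque is a convex subset of the affine space $\{x+iy:\Omega(x,y)=1\}$, and it carries the $(2m-1)$-dimensional Lebesgue measure $\lambda_y$. On $B$, the measures $\mu$ and $d\lambda_y\,dy$ agree up to bounded factors. We give the set of pairs of points of $B$ lying on a common plaque the finite measure $d\lambda_y\,d\lambda_y\,dy$.

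\begin{lemma}\label{l:pairs}
For almost every such pair $(q,q')$, we have $\dist(g_{-t}q,g_{-t}q')\to0$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
By Fubini's theorem, for almost every pair the conclusion of Theorem \ref{t:hyp} holds at almost every point of the segment from $q$ to $q'$. By \eqref{e:monotone} and dominated convergence, the length of the image of this segment under $g_{-t}$ tends to zero.
\end{proof}

\subsection{Teichm\"uller discs}

For $q\in\Q^1$ and $\zeta$ in the unit disc $\D$, let $q_\zeta$ be the image of $q$ under the real-linear map $z\mapsto z+\zeta\bar z$. The map $\zeta\mapsto q_\zeta$ is holomorphic from $\D$ to $\Q$. For $q\in\PP$ this can be read off from the periods, and the general case follows by continuity. If $k=\tanh t$, then
$$z+k\bar z=\sqrt{1-k^2}\,(e^t\re z+ie^{-t}\operatorname{Im}z).$$
Conjugating by a rotation, we obtain
\begin{equation}\label{e:polar}
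q_\zeta=e^{i\theta}(1-k^2)\,g_t(e^{-i\theta}q),\qquad \zeta=ke^{i\theta},\quad k=\tanh t.
\end{equation}

A holomorphic vector field $V$ on $\T$ defines a holomorphic function
$$H_V(q)=\langle q,V(\pi q)\rangle$$
on $\Q$, which is linear on each fiber and determines $V$. Given $V$ and $q\in\Q^1$, we define two holomorphic functions on $\D$ by
\begin{equation}\label{e:hp}
h(\zeta)=H_V(q_\zeta),\qquad p(\zeta)=\frac{a-\bar a\zeta^2-h(\zeta)}{\zeta},\qquad\text{where }a=h(0).
\end{equation}

\begin{lemma}\label{l:disc}
Let $t>0$, $\zeta=e^{i\theta}\tanh t$ and $q'=e^{-i\theta}q$. Then
\begin{align}
H_V(g_tq')&=e^{-i\theta}\cosh^2(t)\,h(\zeta),\label{e:h}\\
\re H_V(q')-\re H_V(g_tq')&=\sinh(t)\cosh(t)\,\re p(\zeta).\label{e:p}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{e:h} follows from \eqref{e:polar}. With $k=\tanh t$, we have
$$k\re p(\zeta)=\re\big(e^{-i\theta}\zeta p(\zeta)\big)=(1-k^2)\re(e^{-i\theta}a)-\re\big(e^{-i\theta}h(\zeta)\big).$$
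Since $e^{-i\theta}a=H_V(q')$, dividing by $1-k^2$ gives \eqref{e:p}.
\end{proof}

\subsection{Results on the Teichm\"uller metric}

\begin{theorem}[\cite{Royden,EK}]\label{t:royden}
The distance $d$ is the Kobayashi distance of $\T$. In particular, $d(f(X),f(Y))\leq d(X,Y)$ for all $f\in\Hol(\T)$. If $m\geq2$, the group of biholomorphic automorphisms of $\T$ is countable.
\end{theorem}

\begin{theorem}[\cite{Earle,Rees}]\label{t:variation}
The function $d$ is of class $C^2$ off the diagonal of $\T\times\T$. For $q\in\Q^1$ and $t>0$, its derivative at $(\pi q,\pi g_tq)$ is
$$(v,w)\mapsto\re\langle g_tq,w\rangle-\re\langle q,v\rangle.$$
\end{theorem}

The formula for the derivative is Earle's, and the $C^2$ regularity is due to Rees.

\section{Self-maps near the identity}

In this section $m\geq2$, and we prove Theorem \ref{t:isolated}. The argument concerns the following class of vector fields.

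\begin{definition}
A holomorphic vector field $V$ on $\T$ is {\bf dissipative} if
$$\re H_V(g_tq)\leq\re H_V(q)\qquad\text{for all }q\in\Q^1\text{ and }t>0.$$
\end{definition}

This class is preserved by $\Gamma$ and by multiplication by positive constants. The proof has the following steps.

\begin{itemize}
\item[Step 0] Identify $\T$ with a bounded domain in $\C^m$, so that vector fields become maps $\T\to\C^m$. Fix $o\in\T$, let $K_R$ be the closed $d$-ball of radius $R$ about $o$, and put $\|V\|_R=\max_{K_R}|V|$.
\item[Step 1] Prove a Harnack inequality for fields that are dissipative up to an error.
\item[Step 2] Show that if the identity is not isolated, then there is a nonzero dissipative field $V$.
\item[Step 3] Show that $e^{-2t}H_V(g_tq)$ has a nonzero limit for almost every $q$.
\item[Step 4] Move $V$ by mapping classes and rescale it, so that the associated function is nearly constant on a definite part of a plaque.
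\item[Step 5] Pass to a limit, and obtain a field $W$ for which $H_W$ is locally $i$ times the square of a real linear form in the periods.
\item[Step 6] Show that $W$ generates a group of automorphisms, contradicting Theorem \ref{t:royden}.
\end{itemize}

\subsection{Step 1}

\begin{lemma}\label{l:harnack}
For $R\geq1$ and $0<\delta\leq\frac12$ there is a constant $C$ with the following property. Suppose that $\eta\geq0$ and that a holomorphic vector field $V$ on $\T$ satisfies
$$\re H_V(g_{R+2\delta}\,q)\leq\re H_V(q)+\eta\qquad\text{for all }q\in\Q^1\text{ with }\pi q\in K_\delta.$$
Then $\|V\|_R\leq C(\|V\|_1+\eta)$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $V$, $\eta$ and $q$. Let $q\in\Q^1$ lie over $K_\delta$, and define $h$, $p$ and $a$ by \eqref{e:hp}. For $|\zeta|\leq\tanh\frac12$, the differential $q_\zeta$ lies over $K_1$ and has area at most one, so $|h(\zeta)|\leq C\|V\|_1$. Hence $|a|$ and $|p(0)|=|h'(0)|$ are at most $C\|V\|_1$.

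The hypothesis applies to every $e^{-i\theta}q$. By \eqref{e:p}, it gives $\re p\geq-C\eta$ on the circle $|\zeta|=\tanh(R+2\delta)$. The Borel--Carath\'eodory inequality now bounds $|p|$, and therefore $|h|$, by $C(\|V\|_1+\eta)$ on the disc $|\zeta|\leq\tanh(R+\delta)$. By \eqref{e:h},
\begin{equation}\label{e:radial}
|H_V(g_tq)|\leq C(\|V\|_1+\eta)\qquad\text{for }\pi q\in K_\delta,\quad 0<t\leq R+\delta.
\end{equation}

For $X\neq Y$, write $Y=\pi(g_tq)$ with $q\in\Q^1(X)$ and $t>0$, and set $q(X,Y)=g_tq$. This element of $\Q^1(Y)$ depends continuously on $Y$, and \eqref{e:radial} applies to it whenever $X\in K_\delta$ and $Y\in K_R$.

Fix $Y\in K_R$. Since $-q(X,Y)$ is the initial differential of the geodesic from $Y$ to $X$, Teichm\"uller's theorem shows that the differentials $q(X,Y)$ with $X\in K_\delta\setminus\{Y\}$ contain a nonempty open subset of $\Q^1(Y)$. So we can choose $X_1,\dots,X_m\in K_\delta\setminus\{Y\}$ for which the $q(X_j,Y)$ form a basis of $\Q(Y)$. By continuity, there is a constant $C_Y$ such that
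$$|V(Y')|\leq C_Y\max_j|H_V(q(X_j,Y'))|$$
for all $Y'$ in a neighborhood of $Y$ that does not depend on $V$. Finitely many such neighborhoods cover $K_R$, and \eqref{e:radial} completes the proof.
\end{proof}

Taking $\eta=0$ and applying Montel's theorem, we obtain a compactness statement.

\begin{corollary}\label{c:compact}
Any sequence of dissipative fields $V_k$ with $\|V_k\|_1\leq1$ has a subsequence that converges locally uniformly on $\T$.
\end{corollary}

\subsection{Step 2}

\begin{proposition}\label{p:field}
If the identity is not isolated in $\Hol(\T)$, then $\T$ carries a nonzero dissipative field.
\end{proposition}

\begin{proof}
Let $f_k\to\id$ in $\Hol(\T)$ with $f_k\neq\id$, and regard $F_k=f_k-\id$ as a vector field. Then $|F_k|$ is bounded by the Euclidean diameter $\Delta$ of $\T$, and $\|F_k\|_R\to0$ for each $R$. By the identity theorem, $\epsilon_k=\|F_k\|_1$ is positive.

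Fix $\rho,t>0$. The pairs $(X,Y)=(\pi q,\pi g_tq)$, with $q\in\Q^1$ over $K_\rho$, form a compact set disjoint from the diagonal. By Theorem \ref{t:royden}, $d(f_k(X),f_k(Y))\leq d(X,Y)$. Theorem \ref{t:variation} and Taylor's formula therefore give, for all large $k$ and all such $q$,
\begin{equation}\label{e:taylor}
\re H_{F_k}(g_tq)\leq\re H_{F_k}(q)+C_{\rho,t}\|F_k\|_{\rho+t}^2.
\end{equation}
Let $R\geq1$ and $0<\delta\leq\frac12$. Taking $\rho=\delta$ and $t=R+2\delta$, Lemma \ref{l:harnack} yields
\begin{equation}\label{e:boot}
\|F_k\|_R\leq C\big(\epsilon_k+\|F_k\|_{R+3\delta}^2\big).
\end{equation}

To control the last term, apply Hadamard's three circles theorem to the maps $\zeta\mapsto F_k(\pi q_\zeta)$ with $q\in\Q^1(o)$. It gives
$$\|F_k\|_{R+3\delta}\leq\Delta^{1-\alpha}\|F_k\|_R^{\alpha},\qquad\alpha=\frac{\log\tanh(R+3\delta)}{\log\tanh R}.$$
Choose $\delta$, depending on $R$, so small that $\alpha>\frac12$. Since $\|F_k\|_R\to0$, the last term of \eqref{e:boot} is then $o(\|F_k\|_R)$. Hence $\|F_k\|_R\leq C_R\,\epsilon_k$ for all large $k$.

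This holds for every $R$, so a subsequence of $F_k/\epsilon_k$ converges locally uniformly to a holomorphic field $V$ with $\|V\|_1=1$. After dividing \eqref{e:taylor} by $\epsilon_k$, the error term is $O(\epsilon_k)$. Thus $V$ is dissipative.
\end{proof}

\subsection{Step 3}

\begin{lemma}\label{l:fatou}
Let $V$ be a nonzero dissipative field. For $\mu$-almost every $q\in\PP^1$, the limit
$$L(q)=\lim_{t\to\infty}e^{-2t}H_V(g_tq)$$
exists in $\C$ and is not zero.
\end{lemma}

\begin{proof}
The zero set of $H_V$ is a proper analytic subset of $\Q$ that is invariant under scaling. So $H_V(q)\neq0$ for $\mu$-almost every $q$. Fix such a $q$, and consider the functions \eqref{e:hp}. By \eqref{e:p} we have $\re p\geq0$. Hence $1/(1+p)$ and $h/(1+p)$ are bounded holomorphic functions on $\D$, and neither vanishes at $0$. By the theorems of Fatou and of F.~and M.~Riesz, both have nonzero radial limits at almost every point of the circle. So $h$ has a finite nonzero radial limit almost everywhere.

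By \eqref{e:h}, the conclusion of the lemma holds at $e^{-i\theta}q$ for almost every $\theta$. Since $\mu$ is invariant under rotations, Fubini's theorem finishes the proof.
\end{proof}

\subsection{Step 4}

The fixed set of a nontrivial element of $\Gamma$ is a proper analytic subset of $\T$, so some point of $\PP^1$ has trivial stabilizer. Choose an open ball $O$ about this point in a period chart, small enough that its translates under $\Gamma$ are pairwise disjoint. Let $B\subset O$ be the box defined by a smaller concentric ball. There is $r>0$ such that $O$ contains the $r$-neighborhood of $B$ for the metric $\dist$. Distinct translates of $B$ are therefore at distance at least $r$. From now on we identify points of $O$ with their periods.

\begin{proposition}\label{p:plaque}
Suppose that $\T$ carries a nonzero dissipative field. Then there are dissipative fields $V_k$, compact subsets $S_k$ of plaques $B_{y_k}$, and a complex number $\ell\neq0$ such that $\inf_k\lambda_{y_k}(S_k)>0$ and
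\begin{equation}\label{e:const}
\sup_{q\in S_k}\ \sup_{0\leq s\leq1}\big|H_{V_k}(g_sq)-e^{2s}\ell\big|\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be a nonzero dissipative field. By Lemma \ref{l:fatou} and Egorov's theorem, there is a compact set $A\subset B$ of positive measure on which $e^{-2t}H_V\circ g_t$ converges uniformly to a nowhere vanishing function $L$. Being a uniform limit, $L$ is continuous on $A$.

The set $A$ injects into $\PP^1/\Gamma$. By Theorem \ref{t:finite} and the mean ergodic theorem, there are times $t_k\to\infty$ for which the compact sets
$$A_k=\{q\in A:\ g_{-t_k}q\in\Gamma A\}$$
have measure bounded away from zero. By the Cauchy--Schwarz inequality, there is $c>0$ with
$$\int\lambda_y(A_k\cap B_y)^2\,dy\geq c\qquad\text{for all }k.$$
The left side is the measure of the set of pairs of points of $A_k$ that lie on a common plaque. By Lemma \ref{l:pairs}, we can choose $\delta_k\to0$ so slowly that the measure of the set of pairs with $\dist(g_{-t_k}q,g_{-t_k}q')>\delta_k$ tends to zero. Discard finitely many $k$. Fubini's theorem then provides $q_k\in A_k$, lying on a plaque $B_{y_k}$, such that the sets
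$$S_k=\{q\in A_k\cap B_{y_k}:\ \dist(g_{-t_k}q,g_{-t_k}q_k)\leq\delta_k\}$$
satisfy $\inf_k\lambda_{y_k}(S_k)>0$.

Write $g_{-t_k}q_k=\gamma_ka_k$ with $\gamma_k\in\Gamma$ and $a_k\in A$. After passing to a subsequence, $\delta_k<r$ and $a_k\to a_\infty\in A$. Put
$$\ell=L(a_\infty),\qquad V_k=e^{-2t_k}(\gamma_k)_*V.$$
Let $q\in S_k$. Then $g_{-t_k}q$ belongs to $\Gamma A$ and is at distance less than $r$ from $\gamma_kA$. So $g_{-t_k}q=\gamma_ka$ for some $a\in A$ with $\dist(a,a_k)\leq\delta_k$. It follows that
$$H_{V_k}(g_sq)=e^{-2t_k}H_V(g_{t_k+s}\,a)=e^{2s}L(a)+o(1)=e^{2s}\ell+o(1),$$
uniformly for $q\in S_k$ and $0\leq s\leq1$.
\end{proof}

\subsection{Step 5}

Proposition \ref{p:plaque} controls $H_{V_k}$ only on a thin subset of $\Q$, and it does not say that the fields $V_k$ are bounded. Corollary \ref{c:compact} supplies what is missing.

\begin{proposition}\label{p:limit}
Suppose that $\T$ carries a nonzero dissipative field. Then there are a holomorphic vector field $W$ on $\T$ and a nonzero vector $y\in E$ such that
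$$H_W(z)=i\,\Omega(z,y)^2\qquad\text{for all }z\in O.$$
\end{proposition}

\begin{proof}
Take $V_k$, $S_k$, $y_k$ and $\ell$ from Proposition \ref{p:plaque}, and let $\beta_k=1/\max(1,\|V_k\|_1)$. By Corollary \ref{c:compact}, we may pass to a subsequence along which $\beta_kV_k$ converges locally uniformly to a holomorphic field $V_\infty$. We may also assume that $\beta_k\to\beta\in[0,1]$ and $y_k\to y$. Since $B$ is compact and consists of differentials of area one, $y\neq0$.

For a small fixed $s_0\in(0,1]$, define
$$Z_k=\{e^{2s}x:\ x+iy_k\in S_k,\ 0\leq s\leq s_0\}\subset E.$$
If $s_0$ is small enough, all the sets $Z_k+iy_k$ lie in one compact subset of $O$. The hyperplanes $\{x:\Omega(x,y_k)=1\}$ stay a definite distance from the origin, so the Lebesgue measure of $Z_k$ in $E$ is bounded away from zero.

Let $q=x+iy_k\in S_k$ and $u=e^{2s}x$. The point $u+iy_k$ is the differential $e^{2s}g_sq$, and $\Omega(u,y_k)=e^{2s}$. As $H_{V_k}$ is linear on fibers, \eqref{e:const} gives
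\begin{equation}\label{e:slice}
\sup_{u\in Z_k}\big|H_{V_k}(u+iy_k)-\ell\,\Omega(u,y_k)^2\big|\longrightarrow0.
\end{equation}
The sets $Z_k$ are uniformly bounded, so the set $Z$ of points belonging to infinitely many of them has positive measure. Multiply \eqref{e:slice} by $\beta_k$ and let $k\to\infty$. Since $\Omega(u+iy,y)=\Omega(u,y)$, we find that the holomorphic function
$$G(z)=H_{V_\infty}(z)-\beta\ell\,\Omega(z,y)^2$$
vanishes on $Z+iy$. Its restriction to the convex slice $(E+iy)\cap O$ is real-analytic, so it vanishes on the whole slice. The slice is totally real of maximal dimension, and hence $G=0$ on $O$.

If $\beta$ were zero, we would have $\|V_\infty\|_1=1$. But $H_{V_\infty}$ would vanish on $O$, and so on all of $\Q$, which is impossible. Thus $\beta>0$, and we take $W=iV_\infty/(\beta\ell)$.
\end{proof}

\subsection{Step 6}

\begin{proposition}\label{p:killing}
The field $W$ of Proposition \ref{p:limit} generates a one-parameter group of biholomorphic automorphisms of $\T$.
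\end{proposition}

\begin{proof}
Let $q\in O\cap\PP^1$ have periods $z$, and put $b=\Omega(z,y)$. For small $\zeta$, the periods of $q_\zeta$ are $z+\zeta\bar z$. Because $y$ is real, $\Omega(\bar z,y)=\bar b$. The functions \eqref{e:hp} associated to $W$ and $q$ are therefore
$$h(\zeta)=i(b+\zeta\bar b)^2,\qquad p(\zeta)=-2i|b|^2,$$
first for small $\zeta$ and then on all of $\D$. In particular $\re p=0$. By \eqref{e:p}, for each $t>0$ we have
\begin{equation}\label{e:killing}
\re H_W(g_tq)=\re H_W(q).
\end{equation}
By scaling, this holds on a nonempty open subset of $\PP$. Both sides are real-analytic functions of $q$ on the connected manifold $\PP$, so \eqref{e:killing} holds throughout $\PP$. By continuity it holds on $\Q^1$.

By Theorem \ref{t:variation} and \eqref{e:killing}, the distance between two integral curves of $W$ is constant for as long as both are defined. In particular, for a single integral curve $\xi$, the distance $d(\xi(s),\xi(s+s'))$ does not depend on $s$. So $\xi$ stays in a compact ball during any bounded time interval, and it is defined for all real times. The flow of a holomorphic field consists of holomorphic maps, and the proposition follows.
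\end{proof}

\begin{proof}[Proof of Theorem \ref{t:isolated}]
Suppose that the identity is not isolated. By Propositions \ref{p:field}, \ref{p:limit} and \ref{p:killing}, a nonzero vector field $W$ generates a one-parameter group of automorphisms of $\T$. Each orbit of this group is connected, and it is countable by Theorem \ref{t:royden}. So every orbit is a point and $W=0$, a contradiction.
\end{proof}

Theorem \ref{t:isolated} can be restated as a stable form of Cartan's uniqueness theorem.

\begin{corollary}
Let $m\geq2$ and $X\in\T$. There is $\epsilon>0$ such that the only $f\in\Hol(\T)$ with $|f(X)-X|+\|Df(X)-I\|<\epsilon$ is the identity.
\end{corollary}

\begin{proof}
Otherwise there are $f_k\neq\id$ with $f_k(X)\to X$ and $Df_k(X)\to I$. These maps are $1$-Lipschitz for $d$, so a subsequence converges to some $f\in\Hol(\T)$. Then $f(X)=X$ and $Df(X)=I$. Cartan's theorem for bounded domains gives $f=\id$, which contradicts Theorem \ref{t:isolated}.
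\end{proof}

\section{Characterizations of the one-dimensional Teichm\"uller spaces}

It remains to deduce Theorem \ref{t:tfae}. We again allow any $m\geq1$.

\begin{proof}[Proof of Theorem \ref{t:tfae}]
Theorem \ref{t:isolated} says that (\ref{i:noniso}) implies (\ref{i:one}). Lemmas \ref{l:first}--\ref{l:last} below provide the chains
$$\text{(\ref{i:one})}\Rightarrow\text{(\ref{i:convex})}\Rightarrow\text{(\ref{i:star})}\Rightarrow\text{(\ref{i:contr})}\Rightarrow\text{(\ref{i:noniso})}
\qquad\text{and}\qquad
\text{(\ref{i:star})}\Rightarrow\text{(\ref{i:semi})}\Rightarrow\text{(\ref{i:noniso})},$$
so all six conditions are equivalent.
\end{proof}

\begin{lemma}\label{l:first}
Condition (\ref{i:one}) implies (\ref{i:convex}), and (\ref{i:convex}) implies (\ref{i:star}).
\end{lemma}

\begin{proof}
If $m=1$, then $\T$ is biholomorphic to $\D$. A convex domain is star-shaped about any of its points.
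\end{proof}

\begin{lemma}
Condition (\ref{i:star}) implies both (\ref{i:contr}) and (\ref{i:semi}).
\end{lemma}

\begin{proof}
Realize $\T$ as a domain that is star-shaped about the origin. The maps $z\mapsto(1-s)z$, for $0\leq s\leq1$, join the identity to a constant in $\Hol(\T)$. The maps $z\mapsto e^{-s}z$, for $s\geq0$, form a nonconstant one-parameter semigroup.
\end{proof}

\begin{lemma}\label{l:last}
Each of the conditions (\ref{i:contr}) and (\ref{i:semi}) implies (\ref{i:noniso}).
\end{lemma}

\begin{proof}
Either condition gives a nonconstant path $(f_s)$ in $\Hol(\T)$ with $f_0=\id$. If the identity were isolated, the set $\{s:f_s=\id\}$ would be nonempty, open and closed, and the path would be constant.
\end{proof}

\end{document}
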